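\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,times}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{notation}[theorem]{Notation}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\e}{\mathrm{e}}

\begin{document}

\title{From the 2nd Law of Thermodynamics to the Instability of Many--Body Localization}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider infinite quantum spin systems on $\Z^d$ with bounded disorder of any strength. Every cube of side $\ell$ carries in addition an independent Gaussian random interaction of size $\lambda_\ell$. Suppose that $\lambda_\ell$ decays more slowly than exponentially in the volume $\ell^d$. We prove that, however weak the perturbation, typical product states thermalize and the dynamics is almost surely weakly mixing at infinite temperature. In particular, no local integral of motion survives. This covers subexponential decay for $d=1$ and exponential decay for $d\geq2$, two regimes in which De Roeck and Huveneers predicted that many--body localization is unstable. For $\lambda_\ell=\varepsilon\alpha^{\ell^d}$, we exclude complete families of local integrals of motion whenever $\alpha>1/\sqrt2$. This is the threshold of the one--dimensional avalanche theory. The proof compares two bounds on a second--order response function, one given by the 2nd law and the other by positivity. Nearest--neighbor models in dimension $d\geq2$ are not covered.
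\end{abstract}

\tableofcontents

\section{Introduction}

Many--body localization (MBL) is the proposal that strong disorder can prevent an isolated interacting system from ever reaching equilibrium \cite{BAA,AABS}. In its standard form, it asserts that each spin can be dressed into a conserved quasi--local observable, called a local integral of motion (LIOM) \cite{SPA,HNO}.

For MBL to be a phase of matter, these observables must survive small perturbations. De Roeck and Huveneers \cite{DH} predicted that they do not if $d\geq2$, or if $d=1$ and the interactions decay more slowly than exponentially. For $d=1$, couplings that decay like $\alpha^\ell$ with the distance $\ell$ should already destroy localization when $\alpha>1/\sqrt2$ \cite{LHD}. This avalanche theory assumes eigenstate thermalization at each of its steps, and it is hard to test numerically. See \cite{DI,SLSVZ} for reviews.

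Most rigorous results concern the localized side. Imbrie \cite{I} derived MBL for a spin chain from an assumption on level statistics, and \cite{DGHP} proves the absence of normal heat conduction in strongly disordered chains.

On the delocalized side, Deutsch \cite{D} proposed to perturb the Hamiltonian by a random matrix. Eigenvectors of such models are now well understood \cite{SW,CEHK}, but the random matrix then acts on the whole of a finite system. Pilatowsky--Cameo and Choi \cite{PC} prove thermalization of typical product states for local Hamiltonians. They assume translation invariance and non--degenerate spectral gaps, and they take the long--time limit at fixed volume. Structural results for infinite translation invariant systems are given in \cite{JPT,JPS}. We know of no proof of the predicted instability for an infinite disordered system.

We give one here for Gaussian quasi--local perturbations. To an arbitrary short--range interaction we add, on every cube of side $\ell$, an independent GUE matrix multiplied by $\lambda_\ell$. The relevant parameter is
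\begin{equation}
\gamma:=\liminf_{\ell\to\infty}\ \ell^{-d}\ln(1/\lambda_\ell)\ . \label{gamma}
\end{equation}
It depends neither on the disorder nor on the overall size of the perturbation. It vanishes for subexponential decay if $d=1$, and for exponential decay at any rate if $d\geq2$. Our results are the following:

\begin{itemize}
\item Random initial states whose mean is the tracial state, such as random spin configurations, relax locally to the tracial state. At times $T$ somewhat larger than $\lambda_\ell^{-2}$, the mean square deviation is at most of order $\ell^{-d}\ln T$. This also holds for driven systems.

\item If $\gamma=0$, the infinite--temperature dynamics is almost surely weakly mixing. Hence it has no non--trivial square integrable conserved observable, however poorly localized.

\item For every $\gamma$, the information that the system stores locally for all times is at most $2\gamma$ per site. Every family of LIOMs therefore has density at most $2\gamma/\ln2$. No complete family exists if $\gamma<\ln\sqrt2$.
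\end{itemize}

\noindent The perturbation contains many--body terms, and the proof needs them. The prediction of \cite{DH} for nearest--neighbor or two--body interactions remains open.

The difficulty is that a cube is coupled to its surroundings far more strongly than to its own random matrix. That matrix only acts after a time $\lambda_\ell^{-2}$, when the light cone is much larger than the cube. The estimates must thus hold for an essentially arbitrary environment.

Our strategy has parallels with the work of Bru and de Siqueira Pedra \cite{BP} on AC--conductivity in disordered media. They leave the interacting dynamics unsolved, regard the second--order response to a weak field as a quadratic form with a time kernel, and constrain this form by the 2nd law. Higher orders are bounded uniformly in the volume, and an ergodic theorem removes the disorder. We study the transitions out of a subspace of low entropy. The 2nd law bounds the corresponding response from above (Theorem \ref{thm upper}). Positivity of its kernel forces it to grow as long as that subspace is occupied (Theorem \ref{thm lower}). These two estimates are the new ingredients.

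Some other ideas are borrowed. Low--frequency response as an obstruction to localization was studied numerically in \cite{SP}. Divergence of a boson number is a known way to exclude eigenvectors in field theory \cite{AHH}. Bounding a non--equilibrium expectation by an entropy plus an equilibrium exponential moment is standard for hydrodynamic limits \cite{GPV}.

The principal statements are Theorems \ref{thm entropy}, \ref{thm therm} and \ref{thm memory}, together with Corollaries \ref{cor mixing} and \ref{cor liom}. The sections are arranged in this way:

\begin{itemize}
\item Section \ref{sec law} recalls what we need about entropy and response functions.
\item Section \ref{sec model} defines the model.
\item Section \ref{sec entropy} states the two response bounds and deduces that entropy is produced in every large cube.
\item Section \ref{sec mbl} draws the consequences for thermalization and LIOMs.
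\item Section \ref{sec epilogue} compares them with the avalanche theory.
\item Section \ref{sec proofs} contains the remaining proofs.
\end{itemize}

\begin{notation}\mbox{}\newline
The letter $D$ stands for finite constants whose value may change between lines. They depend at most on $d$ and on the size $r$ of the support of the observable considered. Distances in $\Z^d$ refer to the maximum norm, and $\Lambda_\ell:=\{1,\ldots,\ell\}^d$.
\end{notation}

\section{2nd Law of Thermodynamics and Response Functions\label{sec law}}

For finite $\Lambda\subset\Z^d$, let $\U_\Lambda$ be the matrix algebra of the spins $1/2$ in $\Lambda$. Let $\U$ be the quasi--local $C^*$--algebra, $\{\chi_x\}_{x\in\Z^d}$ its translations and $\tr$ its tracial state. Thus $\tr(\mathbf 1)=1$. We put $\|A\|_2^2:=\tr(A^*A)$ and denote by $\Pi_\Lambda$ the trace preserving conditional expectation onto $\U_\Lambda$. The Pauli strings in $\Lambda$ form an orthonormal basis of $\U_\Lambda$.

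A \emph{density} is a positive $\varrho\in\U_\Lambda$ with $\tr(\varrho)=1$. It satisfies $\varrho\leq2^{|\Lambda|}$. Its relative entropy with respect to the trace,
\[
S(\varrho):=\tr(\varrho\ln\varrho)\geq0\ ,
\]
equals $|\Lambda|\ln2$ minus its von Neumann entropy. We use four standard facts. See \cite{OP} for the first three.

\begin{itemize}
\item[(S1)] $S$ is convex. If $\bar\varrho$ is the mean of $\varrho_1,\ldots,\varrho_m$, then $m^{-1}\sum_jS(\varrho_j)\leq S(\bar\varrho)+\ln m$.
\item[(S2)] $\sum_jS(\Pi_{Q_j}\varrho)\leq S(\varrho)$ for disjoint sets $Q_j$.
\item[(S3)] $|\tr(\varrho A)-\tr(A)|^2\leq2\|A\|^2S(\varrho)$ (Pinsker's inequality).
\item[(S4)] Let $z$ be uniform in $\{\pm1\}^n$ and let $\varrho_z$ be densities with mean $\mathbf 1$. If, for each $j$, some measurement guesses $z_j$ with error probability $p_j$, then
\[
\E[S(\varrho_z)]\geq\sum\nolimits_j\big(\ln2-2\sqrt{p_j}\big)\ .
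\]
\end{itemize}

\noindent (S4) is the bound for random access codes of \cite{N}. Indeed, its left side is the mutual information between $z$ and the system. As the $z_j$ are independent, it dominates the sum of the mutual informations with each $z_j$. One concludes by the Holevo and Fano inequalities, since the binary entropy of $p$ is at most $2\sqrt p$.

Now let $\{\tau_t\}_{t\in\mathbb R}$ be a strongly continuous group of $*$--automorphisms of $\U$, and let $B=B^*\in\U$. The kernel $\tr(\tau_s(B)\tau_t(B))$ is positive definite. By Bochner's theorem there is a finite positive measure $\mathfrak m$ with
\begin{equation}
\Big\|\int_0^T\tau_t(B)\,\dd t\Big\|_2^2=T^2\mathfrak m(\{0\})+2\int_{\nu\neq0}\big(1-\cos(T\nu)\big)\nu^{-2}\,\mathfrak m(\dd\nu)\ . \label{LK}
\end{equation}
This is the infinite--temperature analogue of the L\'evy--Khintchine representation in \cite[Theorem 5.2]{BP}, with $\mathfrak m$ as excitation measure. Below we replace $B$ by transition operators and $\tr$ by a non--equilibrium state. The sum of the resulting responses turns out to be exactly the mean of an integer--valued observable, which counts transitions. The 2nd law suggests that entropy--increasing transitions cannot be more numerous than the initial lack of entropy allows. Theorem \ref{thm upper} makes this precise.

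\section{$C^*$--Dynamical Systems for Spins in Disordered Media\label{sec model}}

\subsection{Banach Space of Short--Range Interactions}

An interaction $\Phi$ assigns to each finite $X\subset\Z^d$ a continuous map $t\mapsto\Phi_X(t)=\Phi_X(t)^*\in\U_X$. It is \emph{autonomous} if these maps are constant. Let $\mathcal W$ be the space of interactions with
\[
\|\Phi\|_{\mathcal W}:=\sup_{x\in\Z^d}\sum_{X\ni x}(1+\mathrm{diam}\,X)^{d+1}\sup_{t}\|\Phi_X(t)\|<\infty\ .
\]
For finite $\Lambda$, let $U_{t,s}$ be the propagator of the Hamiltonian $\sum_{X\subset\Lambda}\Phi_X(t)$. By Lieb--Robinson bounds \cite{NSY}, $U_{t,s}^*AU_{t,s}$ converges in norm as $\Lambda\uparrow\Z^d$, locally uniformly in time, for all $\Phi\in\mathcal W$ and $A\in\U$. The limits define $*$--automorphisms $\tau_{t,s}$ of $\U$. We write $U_t:=U_{t,0}$ and $\tau_t:=\tau_{t,0}$.

\subsection{Disordered Media with Gaussian Perturbations}

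The random system has three ingredients.

\begin{itemize}
\item[$\Phi$:] The unperturbed interaction is deterministic or random, with $\|\Phi\|_{\mathcal W}\leq J_0$ for some constant $J_0$. We call it \emph{ergodic} if it is autonomous and its law is invariant and ergodic under translations. An example is the Heisenberg model in bounded i.i.d.\ fields of any strength.

\item[$G$:] For each translate $B$ of each cube $\Lambda_\ell$, let
\begin{equation}
G_B:=N^{-1}\sum\nolimits_\sigma g_{B,\sigma}\,\sigma\ ,\qquad N:=2^{\ell^d}\ . \label{GUE}
\end{equation}
The sum runs over the $N^2$ Pauli strings in $B$, and all $g_{B,\sigma}$ are independent standard real Gaussians. Thus $G_B$ is a GUE matrix with entries of variance $1/N$. By \cite[Section 3]{HT},
\begin{equation}
\mathbb P(\|G_B\|>3)\leq2N\e^{-N/2}\ . \label{tail}
\end{equation}

\item[$\psi$:] The initial state is a random state on $\U$ with $\E[\psi\,|\,\Phi]=\tr$. The pair $(\Phi,\psi)$ is independent of the matrices $G_B$. Examples are uniformly random configurations of up and down spins, and products of independent uniformly distributed pure states.
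\end{itemize}

Fix numbers $\lambda_\ell\geq0$ such that
\[
J:=J_0+3\sum_{\ell\geq1}\ell^{2d+1}\lambda_\ell<\infty\ .
\]
For every $\ell$ and every cube $B$ of side $\ell$, add to $\Phi_B$ the time--independent term
\[
\lambda_\ell\,G_B\,\mathbf 1[\|G_B\|\leq3]\ .
\]
The truncation ensures that the total interaction always has norm at most $J$. From now on, $\tau_t$ denotes its dynamics. If $\lambda_\ell>0$, set
\begin{equation}
T_\ell:=J\ell^{5d}\lambda_\ell^{-2}\ . \label{Tl}
\end{equation}
Since $J\geq3\lambda_\ell$, we have $JT_\ell\geq9\ell^{5d}$ and $\lambda_\ell T_\ell\geq3$.

\section{Entropy Production from Excitation Numbers\label{sec entropy}}

In this section we fix $T>0$, a side $\ell$ with $\lambda:=\lambda_\ell>0$, and disjoint cubes $B_1,\ldots,B_M$ of side $\ell$. We freeze $\Phi$ and all matrices except $G_b:=G_{B_b}$, $b=1,\ldots,M$. The expectation over these is $\E_G$. Here $\psi$ is any random state that is independent of $G_1,\ldots,G_M$ and satisfies
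\begin{equation}
\E_\psi[\psi]=\tr\ ,\qquad\psi\leq N^M\,\tr\ . \label{ensemble}
\end{equation}
Its law may depend on the frozen variables.

\subsection{Excitation Numbers}

Let $P_b\in\U_{B_b}$ be projections with $\tr(P_b)\leq\kappa$. They may depend measurably on $\psi$, but not on $G_1,\ldots,G_M$.

Take a finite set $\Lambda$ that contains all the cubes $B_b$. Let $\varrho\in\U_\Lambda$ be the density of the restriction of $\psi$. Let $U_{t,s}$ be the propagator of the total interaction in $\Lambda$, with $G_1,\ldots,G_M$ \emph{not} truncated. This makes no difference on the event
\[
\Omega_0:=\{\|G_b\|\leq3\text{ for }b=1,\ldots,M\}\ .
\]
Choose an orthonormal basis $e_1,\ldots,e_N$ of the Hilbert space of $B_b$ whose first vectors span the range of $P_b$. The transitions out of this range are
\[
\mathcal K_b:=\big\{N^{-1/2}|e_i\rangle\langle e_j|\ :\ i\leq N,\ j\leq\mathrm{rank}\,P_b\big\}\ .
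\]
For all $Y\in\U_\Lambda$, they satisfy
\begin{equation}
\sum_{K\in\mathcal K_b}KK^*=\tr(P_b)\mathbf 1\ ,\qquad\sum_{K\in\mathcal K_b}K^*YK=P_b\,\Pi_{\Lambda\setminus B_b}(Y)\ . \label{kraus}
\end{equation}

\begin{definition}[Excitation numbers]\mbox{}\newline
The excitation number of the cube $B_b$ up to time $T$ is
\[
\mathbf X_b:=\lambda^2\sum_{K\in\mathcal K_b}\Big\|\int_0^TU_t^*KU_t\,\varrho^{1/2}\,\dd t\Big\|_2^2\ .
\]
\end{definition}

\noindent Compare with (\ref{LK}). By (\ref{kraus}), $\mathbf X_b$ does not depend on the basis. The next two estimates are uniform in $\Lambda$ and are proven in Section \ref{sec excitation}.

\begin{theorem}[2nd law for excitation numbers]\label{thm upper}\mbox{}\newline
For every realization of $\psi$,
\[
\sum_{b=1}^M\E_G[\mathbf X_b]\leq M\big(\ln N+2\kappa\lambda^2T^2\big)\ .
\]
\end{theorem}

\begin{theorem}[Growth of excitation numbers]\label{thm lower}\mbox{}\newline
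Let $JT\geq2$ and $p_b(t):=\E_\psi[\tr(P_bU_t\varrho U_t^*)]$. Then, on $\Omega_0$,
\[
\E_\psi[\mathbf X_b]\geq\frac{\lambda^2}{3J\ell^d}\int_0^Tp_b(t)^3\,\dd t\ .
\]
\end{theorem}

\subsection{Entropy Production}

We return to the infinite system. For each realization of $\psi$, define the density $\bar\varrho_b\in\U_{B_b}$ by
\[
\tr(\bar\varrho_bA)=\frac1T\int_0^T\E_G[\psi(\tau_t(A))]\,\dd t\ ,\qquad A\in\U_{B_b}\ .
\]

\begin{theorem}[Entropy production in cubes]\label{thm entropy}\mbox{}\newline
Assume (\ref{ensemble}), $M\leq N$ and $T\geq T_\ell$. Then
\[
\frac1M\sum_{b=1}^M\E_\psi[S(\bar\varrho_b)]\leq2\ln(\lambda T)+D\ .
\]
\end{theorem}

\begin{proof}
Put $\kappa:=(\lambda T)^{-2}<1$ and let $P_b$ be the spectral projection of $\bar\varrho_b$ for $(\kappa^{-1},\infty)$. It does not depend on $G_1,\ldots,G_M$, and $\tr(P_b)\leq\kappa$. Since $\bar\varrho_b\leq N$,
\begin{equation}
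S(\bar\varrho_b)\leq\ln\kappa^{-1}+\tr(\bar\varrho_bP_b)\ln N\ . \label{split}
\end{equation}
Theorems \ref{thm upper}--\ref{thm lower} and (\ref{Tl}) give
\[
\frac1{MT}\sum_b\int_0^T\E_G\big[\mathbf 1_{\Omega_0}p_b(t)^3\big]\dd t\leq\frac{3J\ell^d(\ln N+2)}{\lambda^2T}\leq9\ell^{-3d}\ .
\]
By Jensen's inequality, the same average of $\mathbf 1_{\Omega_0}p_b(t)$ is at most $3\ell^{-d}$. On $\Omega_0$, $p_b(t)$ tends to $\E_\psi[\psi(\tau_t(P_b))]$ as $\Lambda\uparrow\Z^d$. Dominated convergence and (\ref{tail}) thus yield
\[
\frac1M\sum_b\E_\psi[\tr(\bar\varrho_bP_b)]\leq3\ell^{-d}+2N^2\e^{-N/2}\leq\frac D{\ln N}\ .
\]
Insert this in (\ref{split}).
\end{proof}

\section{Instability of Many--Body Localization\label{sec mbl}}

\subsection{Thermalization}

Let $A=A^*\in\U_{\Lambda_r}$ with $\|A\|\leq1$ and $\tr(A)=0$. For $(\Phi,\psi)$ as in Section \ref{sec model}, the mean square deviation from equilibrium is
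\[
\mathbf M_T(A):=\limsup_{R\to\infty}\frac1{|\Lambda_R|}\sum_{x\in\Lambda_R}\frac1T\int_0^T\E\big[|\psi(\tau_t(\chi_x(A)))|^2\big]\dd t\ .
\]
The square is taken before the time average, so persistent oscillations contribute to it. The space average is redundant if the law of $(\Phi,\psi)$ is translation invariant.

\begin{theorem}[Thermalization]\label{thm therm}\mbox{}\newline
For every $\ell$ with $\lambda_\ell>0$ and every $T\geq T_\ell$,
\[
\mathbf M_T(A)\leq D\,\ell^{-d}\ln(JT)\ .
\]
In particular, the following hold as $T\to\infty$, for any $\varepsilon,c>0$:\newline
\emph{(i)} If $\ell^{-d}\ln\lambda_\ell\to0$, then $\mathbf M_T(A)\to0$.\newline
\emph{(ii)} If $\lambda_\ell=\varepsilon\exp(-c\ell^\theta)$ with $0<\theta<d$, then $\mathbf M_T(A)=\mathcal O((\ln T)^{1-d/\theta})$.\newline
\emph{(iii)} If $\lambda_\ell=\varepsilon\ell^{-a}$ with $a>2d+2$, then $\mathbf M_T(A)=\mathcal O(T^{-d/(2a+5d)}\ln T)$.
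\end{theorem}

\begin{proof}
The bound follows from Theorem \ref{thm entropy} and Lieb--Robinson bounds, see Section \ref{sec local}. For (i), take $\ell=\lceil(k\ln T)^{1/d}\rceil$ with $k$ fixed. Then $T\geq T_\ell$ for large $T$, so $\limsup_T\mathbf M_T(A)\leq D/k$ for every $k$. For (ii) and (iii), take the largest $\ell$ with $T_\ell\leq T$.
\end{proof}

Let $\mathcal H$ be the completion of $\U$ for $\|\cdot\|_2$. If $\Phi$ is autonomous, $\tau_t$ extends to a strongly continuous unitary group on $\mathcal H$. Recall the definition (\ref{gamma}) of $\gamma$.

\begin{corollary}[Weak mixing]\label{cor mixing}\mbox{}\newline
Let $\Phi$ be ergodic and $\gamma=0$. Almost surely, for all $A,B\in\mathcal H$,
\[
\lim_{T\to\infty}\frac1T\int_0^T\big|\tr(B\tau_t(A))-\tr(B)\tr(A)\big|^2\dd t=0\ .
\]
In particular, the multiples of $\mathbf 1$ are the only conserved elements of $\mathcal H$.
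\end{corollary}

\begin{proof}
By density, it suffices to treat the countably many pairs of Pauli strings $B=\sigma$ and $A\neq\mathbf 1$. Let $\psi$ be a product of independent uniformly distributed pure states, independent of $\Phi$. If $\sigma$ acts on $n$ sites, then $\E_\psi[\psi(\sigma)\psi(Y)]=3^{-n}\tr(\sigma Y)$ for all $Y\in\U$, as one checks on Pauli strings. The Cauchy--Schwarz inequality gives
\[
\E\Big[\frac1T\int_0^T|\tr(\sigma\tau_t(A))|^2\dd t\Big]\leq3^n\,\mathbf M_T(A)\ .
\]
As $\gamma=0$, the right side tends to zero along a subsequence of the times $T_\ell$. By the spectral theorem and Wiener's theorem, the time average converges for every realization. Its limit thus vanishes almost surely.
\end{proof}

\subsection{Permanent Memory}

Let $\Phi$ be ergodic. For a cube $Q$, define the channel
\[
\mathcal E_{Q,T}(\varrho):=\frac1T\int_0^T\Pi_Q(\tau_{-t}(\varrho))\,\dd t\ ,\qquad\varrho\in\U_Q\ .
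\]
It sends a density prepared in $Q$ to the time average of the density found there later. By the mean ergodic theorem it converges, as $T\to\infty$, to $\mathcal E_Q:=\Pi_Q\mathcal P$. Here $\mathcal P$ is the orthogonal projection onto the conserved elements of $\mathcal H$. For any channel $\mathcal E$ on $\U_Q$ with $\mathcal E(\mathbf 1)=\mathbf 1$, put
\[
\mathbf I(\mathcal E):=\sup\Big\{\sum\nolimits_zq_zS(\mathcal E(\varrho_z))\ :\ \sum\nolimits_zq_z\varrho_z=\mathbf 1\Big\}\ .
\]
The supremum is over finite families of densities $\varrho_z$ with probabilities $q_z$. Thus $\mathbf I(\mathcal E_Q)$ is the Holevo information that $Q$ can keep forever.

\begin{theorem}[Bound on permanent memory]\label{thm memory}\mbox{}\newline
If $\Phi$ is ergodic, then $\E[\mathbf I(\mathcal E_{\Lambda_k})]\leq2\gamma k^d$ for every $k\in\mathbb N$.
\end{theorem}

\begin{proof}
We may assume $\gamma<\infty$. Let $\ell\to\infty$ along a sequence realizing (\ref{gamma}), and put $T:=T_\ell$. The cube $\Lambda_\ell$ contains $m:=\lfloor\ell/k\rfloor^d$ disjoint translates $Q_1,\ldots,Q_m$ of $\Lambda_k$. Freeze all variables except $G:=G_{\Lambda_\ell}$, and set $\mathcal F_j:=\E_G[\mathcal E_{Q_j,T}]$.

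Take independent random densities $\varrho_j\in\U_{Q_j}$, each with finitely many values and mean $\mathbf 1$. The state with density $\varrho_1\cdots\varrho_m$ satisfies (\ref{ensemble}) with $M=1$ and $B_1=\Lambda_\ell$. Let $\bar\varrho$ be the density of Theorem \ref{thm entropy}. Averaging $\Pi_{Q_j}\bar\varrho$ over all $\varrho_i$ with $i\neq j$ gives $\mathcal F_j(\varrho_j)$. So (S2) and convexity imply
\[
\E_\psi[S(\bar\varrho)]\geq\sum\nolimits_j\E_\psi[S(\mathcal F_j(\varrho_j))]\ .
\]
We apply Theorem \ref{thm entropy} and optimize over the laws of the $\varrho_j$:
\begin{equation}
\sum_{j=1}^m\mathbf I(\mathcal F_j)\leq2\ln(J\ell^{5d}/\lambda_\ell)+D=(2\gamma+o(1))\,\ell^d\ . \label{capacity}
\end{equation}

It remains to replace $\mathcal F_j$ by $\mathcal E_{Q_j}$. The number $\eta(s):=\E\|\mathcal E_{Q_j,s}-\mathcal E_{Q_j}\|$ does not depend on the position of $Q_j$, and it tends to zero as $s\to\infty$. A change of $G$ changes the Hamiltonian by at most $6\lambda_\ell$ in norm, and hence $\mathcal E_{Q_j,s}$ by at most $12\lambda_\ell s$. Therefore, for all $s>0$,
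\[
\E\|\mathcal F_j-\mathcal E_{Q_j}\|\leq\eta(T)+2\eta(s)+12\lambda_\ell s\ .
\]
With $s=\lambda_\ell^{-1/2}$, this tends to zero uniformly in $j$. At fixed $k$, $\mathbf I$ is bounded and uniformly continuous, because $S$ is. Hence $\E[\mathbf I(\mathcal F_j)]\to\E[\mathbf I(\mathcal E_{\Lambda_k})]$ uniformly in $j$. Take the expectation of (\ref{capacity}) and divide by $m$.
\end{proof}

\subsection{Local Integrals of Motion}

Let $\mathfrak M\subset\mathcal H$ be the weak closure of $\U$ in the representation of the trace. Write $B(x,r)$ for the ball of radius $r$ around $x\in\Z^d$. The following definition refers to one realization of the dynamics.

\begin{definition}[Families of LIOMs]\mbox{}\newline
Let $\mathcal S\subset\Z^d$. Commuting self--adjoint unitaries $\{Z_x\}_{x\in\mathcal S}\subset\mathfrak M$ form a family of LIOMs if:\newline
\emph{(i)} $\tau_t(Z_x)=Z_x$ for all $t$ and $x$.\newline
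\emph{(ii)} $\tr(Z_{x_1}\cdots Z_{x_n})=0$ for all $n\geq1$ and distinct $x_1,\ldots,x_n$.\newline
\emph{(iii)} With $\delta_{x,r}:=\|Z_x-\Pi_{B(x,r)}Z_x\|_2^2$,
\[
\delta(r):=\limsup_{R\to\infty}\frac1{|\Lambda_R|}\sum_{x\in\mathcal S\cap\Lambda_R}\delta_{x,r}\ \longrightarrow\ 0\qquad\text{as }r\to\infty\ .
\]
Its density is $\limsup_R|\mathcal S\cap\Lambda_R|/|\Lambda_R|$. It is complete if $\mathcal S=\Z^d$.
\end{definition}

\noindent The dressed spins of \cite{SPA,HNO} would form a complete family. Our conditions are weaker than the usual ones. They allow rare bad regions, and they require neither a decay rate nor a measurable dependence on the disorder.

\begin{corollary}[Density of LIOMs]\label{cor liom}\mbox{}\newline
Let $\Phi$ be ergodic. Almost surely, every family of LIOMs has density at most $2\gamma/\ln2$. In particular, if $\lambda_\ell=\varepsilon\alpha^{\ell^d}$ with $\varepsilon>0$ and $1/\sqrt2<\alpha<1$, then almost surely no complete family exists.
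\end{corollary}

\begin{proof}
The joint law of $\Phi$ and of the i.i.d.\ Gaussians is ergodic. By the ergodic theorem for $\Z^d$ and Theorem \ref{thm memory}, almost surely,
\begin{equation}
\lim_{R\to\infty}\frac1{|\Lambda_R|}\sum_{y\in\Lambda_R}\mathbf I(\mathcal E_{y+\Lambda_k})\leq2\gamma k^d\ ,\qquad k\in\mathbb N\ . \label{ergodic}
\end{equation}
Fix such a realization, a family of LIOMs of density $\rho$, and integers $k>2r$.

For a translate $Q$ of $\Lambda_k$, let $\mathcal S_Q:=\{x\in\mathcal S:B(x,r)\subset Q\}$. For $z$ uniform in $\{\pm1\}^{\mathcal S_Q}$, put
\[
\varrho_z:=\Pi_Q\Big(\prod\nolimits_{x\in\mathcal S_Q}(\mathbf 1+z_xZ_x)\Big)\ .
\]
By (ii), these are densities with mean $\mathbf 1$. Their mean given $z_x$ is $\mathbf 1+z_xY_x$, where $Y_x:=\Pi_QZ_x$ has norm at most one. Applied to $\mathcal E_Q(\varrho_z)$, the measurement $(\mathbf 1\pm Y_x)/2$ returns $z_x$ with probability $(1+\|\mathcal PY_x\|_2^2)/2$. By (i), $Z_x$ is a unit vector in the range of $\mathcal P$, so
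\[
\|\mathcal PY_x\|_2\geq\tr(Z_xY_x)=\|Y_x\|_2^2\geq1-\delta_{x,r}\ .
\]
The error probability is thus at most $\delta_{x,r}$, and (S4) gives
\[
\mathbf I(\mathcal E_Q)\geq\sum\nolimits_{x\in\mathcal S_Q}\big(\ln2-2\sqrt{\delta_{x,r}}\big)\ .
\]
Each $x\in\mathcal S$ lies in $\mathcal S_Q$ for $(k-2r)^d$ translates $Q$. From (\ref{ergodic}) and the Cauchy--Schwarz inequality we obtain
\[
(k-2r)^d\big(\rho\ln2-2\sqrt{\delta(r)}\big)\leq2\gamma k^d\ .
\]
Let $k\to\infty$ and then $r\to\infty$. For the last assertion, note that $\gamma=\ln(1/\alpha)$.
\end{proof}

\section{Epilogue: Level Spacings and Avalanches\label{sec epilogue}}

This section is interpretation, and no proof depends on it.

The matrix elements of $\lambda_\ell G_B$ have size $\lambda_\ell N^{-1/2}$. Up to powers of $\ell$, the level spacing of an isolated cube is $N^{-1}$. The former exceed the latter when $\lambda_\ell\gg N^{-1/2}$, which is the condition $\alpha>1/\sqrt2$. The same comparison gives the avalanche threshold in \cite{DH,LHD}. Corollary \ref{cor liom} shows that it remains sufficient for instability when the cube is strongly coupled to an infinite environment and has no energy levels of its own.

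The constant $2$ in Theorem \ref{thm entropy} also agrees with the Rosenzweig--Porter model. Its eigenvectors spread over about $\lambda^2N$ basis vectors \cite{SW}, which leaves a relative entropy of about $2\ln(1/\lambda)$.

Our mechanism differs from an avalanche. It uses fresh randomness on each scale instead of rare thermal regions, and this is why nearest--neighbor models escape it. We also make no claim about finite temperatures, or about localization for $\gamma>\ln\sqrt2$. For $0<\gamma<\ln\sqrt2$, we do not exclude incomplete families of LIOMs.

\section{Technical Proofs\label{sec proofs}}

\subsection{Study of the Excitation Numbers\label{sec excitation}}

We use the setting of Section \ref{sec entropy}. Let $\mathcal K$ be the disjoint union of the sets $\mathcal K_b$. For $K\in\mathcal K_b$, expand $K=N^{-1}\sum_\sigma u_\sigma(K)\sigma$ in the Pauli strings of $B_b$, and define the complex directional derivative
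\[
\partial_K:=\sum\nolimits_\sigma u_\sigma(K)\frac{\partial}{\partial g_{B_b,\sigma}}\ .
\]
By (\ref{GUE}), $\partial_KG_b=K$. These operators act in the Hilbert space of $\U_\Lambda$--valued functions $F$ of $G_1,\ldots,G_M$, with squared norm $\E_G\|F\|_2^2$.

\begin{lemma}[Number operator]\label{lem number}\mbox{}\newline
The operator $\mathcal N:=\sum_{K\in\mathcal K}\partial_K^*\partial_K$ has spectrum in $\mathbb N_0$. If $F$ is smooth and bounded, with bounded derivatives of every order, then
\begin{equation}
\langle F,\mathcal N(\mathcal N-1)\cdots(\mathcal N-n+1)F\rangle=\sum_{K_1,\ldots,K_n\in\mathcal K}\E_G\|\partial_{K_1}\cdots\partial_{K_n}F\|_2^2\ . \label{factorial}
\end{equation}
\end{lemma}

\begin{proof}
In Gaussian $L^2$, the adjoint of $\partial/\partial g$ is $g-\partial/\partial g$. For $K,K'\in\mathcal K_b$,
\[
\sum\nolimits_\sigma\overline{u_\sigma(K')}u_\sigma(K)=N^2\,\tr(K'^*K)=\delta_{K,K'}\ .
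\]
Different cubes involve different variables. Hence $[\partial_K,\partial_{K'}]=0$ and $[\partial_K,\partial_{K'}^*]=\delta_{K,K'}$ for all $K,K'\in\mathcal K$. These are the canonical commutation relations. They give both assertions on each Wiener chaos, that is, on the finite--dimensional span of the Hermite polynomials of a given degree.

The operator $\mathcal N$ preserves each chaos, and we take it to be the direct sum of its restrictions. For $F$ as in the lemma, integration by parts shows that the Hermite expansion can be differentiated term by term. Each $\partial_K$ lowers the degree by one, so (\ref{factorial}) follows by summing over the degrees.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm upper}]
Fix $\psi$. Then $\varrho$ and $\mathcal K$ do not depend on $G_1,\ldots,G_M$, and $F:=U_T\varrho^{1/2}$ is a unit vector. The Hamiltonian is affine in the Gaussian variables. The Dyson expansion therefore gives
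\begin{equation}
\partial_{K_1}\cdots\partial_{K_n}U_T=(-i\lambda)^n\sum_\pi\int_{0\leq t_n\leq\cdots\leq t_1\leq T}Y_\pi\,\dd t_1\cdots\dd t_n\ , \label{dyson}
\end{equation}
where $\pi$ runs over the permutations of $\{1,\ldots,n\}$ and
\[
Y_\pi:=U_{T,t_1}K_{\pi(1)}U_{t_1,t_2}K_{\pi(2)}\cdots K_{\pi(n)}U_{t_n,0}\ .
\]
This formula holds for real directions, and for complex ones by multilinearity. It shows that Lemma \ref{lem number} applies to $F$. For $n=1$, we find
\begin{equation}
\langle F,\mathcal NF\rangle=\sum\nolimits_b\E_G[\mathbf X_b]\ . \label{mean}
\end{equation}

By (\ref{kraus}), $\sum_{K\in\mathcal K}KK^*\leq M\kappa$. Fix $\pi$ and the times, and sum $Y_\pi Y_\pi^*$ first over $K_{\pi(n)}$, then over $K_{\pi(n-1)}$, and so on. The result is at most $(M\kappa)^n$. Since $\varrho\leq N^M$,
\[
\sum_{K_1,\ldots,K_n}\|Y_\pi\varrho^{1/2}\|_2^2\leq N^M(M\kappa)^n\ .
\]
The $n!$ simplices in (\ref{dyson}) have total volume $T^n$. By Minkowski's inequality, (\ref{factorial}) is thus at most $N^M(M\kappa\lambda^2T^2)^n$.

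Now $\e^j=\sum_{n\geq0}(\e-1)^n\binom jn$ for $j\in\mathbb N_0$. Summing over $n$, we obtain
\[
\langle F,\e^{\mathcal N}F\rangle\leq N^M\exp\big((\e-1)M\kappa\lambda^2T^2\big)\ .
\]
The theorem follows from (\ref{mean}) and Jensen's inequality.
\end{proof}

For the lower bound, fix $b$ and $G_1,\ldots,G_M$, and write $\Pi:=\Pi_{\Lambda\setminus B_b}$. For $P\in\{P_b,\mathbf 1-P_b\}$, introduce the kernel
\[
C_P(s,t):=\E_\psi\big[\Pi(PU_s\varrho U_t^*P)\big]=C_P(t,s)^*\ .
\]
All time integrals below are over $[0,T]$.

\begin{lemma}[Positivity of the response]\label{lem positive}\mbox{}\newline
One has
\[
\E_\psi[\mathbf X_b]\geq\lambda^2\iint\|C_{P_b}(s,t)\|_2^2\,\dd s\,\dd t\ .
\]
\end{lemma}

\begin{proof}
Expand the square in $\mathbf X_b$ and use (\ref{kraus}). As $P_b$ commutes with the range of $\Pi$,
\[
\E_\psi[\mathbf X_b]=\lambda^2\iint\tr\big(\Pi(U_sU_t^*)\,C_{P_b}(t,s)\big)\dd s\,\dd t\ .
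\]
For every projection $P\in\U_{B_b}$, one has $\Pi(Y)=\Pi(PYP)+\Pi((\mathbf 1-P)Y(\mathbf 1-P))$. Moreover, $\E_\psi[\varrho]=\mathbf 1$ and $U_t$ does not depend on $\psi$. Hence
\[
\Pi(U_sU_t^*)=C_{P_b}(s,t)+C_{\mathbf 1-P_b}(s,t)\ .
\]
The first term produces the asserted bound. It remains to see that the second one contributes a non--negative amount.

We have $\Pi(Y)=N^{-2}\sum_\sigma\sigma Y\sigma$, with $\sigma$ running over the Pauli strings in $B_b$. Both kernels are thus averages of kernels of the form $W_sW_t^*$, where $W_s=\sigma PU_s\varrho^{1/2}$. For any two such kernels,
\[
\iint\tr\big(W_sW_t^*\,\tilde W_t\tilde W_s^*\big)\dd s\,\dd t=\Big\|\int W_t^*\tilde W_t\,\dd t\Big\|_2^2\geq0\ .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm lower}]
On $\Omega_0$, the interaction terms that meet $B_b$ have total norm at most $h:=J\ell^d$. Let $V_{s,t}\in\U_{\Lambda\setminus B_b}$ be the propagator of the other terms. By Duhamel's formula, $\|V_{s,t}^*U_s-U_t\|\leq h|s-t|$. Since $V_{s,t}$ is unitary and commutes with $P_b$,
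\begin{align*}
\|C_{P_b}(s,t)\|_2&\geq\big|\tr\big(V_{s,t}^*C_{P_b}(s,t)\big)\big|\\
&=\big|\E_\psi\big[\tr(P_bV_{s,t}^*U_s\varrho U_t^*)\big]\big|\geq p_b(t)-h|s-t|\ .
\end{align*}
As $hT\geq2$, each $t\in[0,T]$ is an endpoint of a subinterval of $[0,T]$ of length $p_b(t)/h$. Integrating over this subinterval gives
\[
\int\|C_{P_b}(s,t)\|_2^2\,\dd s\geq\frac{p_b(t)^3}{3h}\ .
\]
Lemma \ref{lem positive} completes the proof.
\end{proof}

\subsection{Study of Local Observables\label{sec local}}

We prove here the bound of Theorem \ref{thm therm}. After rescaling time, we may assume $J=1$. Then $\lambda:=\lambda_\ell\leq1$ and $T\geq9\ell^{5d}$. Put
\[
n:=\lceil T^{d+4}\rceil\ ,\qquad M:=(3n)^d\ ,\qquad A_x:=\chi_x(A)\ .
\]
We may also assume that
\begin{equation}
\ell\geq2r\ ,\qquad MT^3\leq N\ . \label{nontrivial}
\end{equation}
Otherwise $\ell^{-d}\ln T\geq1/D$, and the bound follows from $\mathbf M_T(A)\leq1$.

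For $y\in\Z^d$, tile the box $\Gamma:=y+\Lambda_{3n\ell}$ by cubes $B_1,\ldots,B_M$ of side $\ell$. Call $x$ \emph{central} if $x+\Lambda_r$ lies inside one of the $n^d$ cubes in the middle of $\Gamma$. The central sites form a set $y+\mathcal C$, where $\mathcal C$ does not depend on $y$ and
\begin{equation}
|\mathcal C|\geq n^d(\ell/2)^d=6^{-d}M\ell^d\ . \label{central}
\end{equation}
Freeze the variables as in Section \ref{sec entropy}.

\medskip\noindent\emph{Step 1: Truncation of the initial state.} Let $\psi':=\psi\circ\Pi_\Gamma$. This random state satisfies (\ref{ensemble}). Put $f_x(t):=\psi'(\tau_t(A_x))$. By Lemma \ref{lem cone}, for central $x$ and $t\in[0,T]$,
\begin{equation}
|\psi(\tau_t(A_x))-f_x(t)|\leq D/T\ . \label{step1}
\end{equation}

\medskip\noindent\emph{Step 2: Self--averaging.} Let $\tilde f_x(t)$ be defined like $f_x(t)$, but without truncating $G_1,\ldots,G_M$. If these matrices change by $\delta G_b$, then $\tilde f_x(t)$ changes by at most $2\lambda T\sum_b\|\delta G_b\|$. Bounding the operator norm by the unnormalized Hilbert--Schmidt norm, we get from (\ref{GUE})
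\[
\|\delta G_b\|^2\leq N^{-1}\sum\nolimits_\sigma|\delta g_{B_b,\sigma}|^2\ .
\]
By the Gaussian Poincar\'e inequality and (\ref{nontrivial}), the variance of $\tilde f_x(t)$ is at most $4\lambda^2T^2M/N\leq4/T$. Moreover, $f_x(t)=\tilde f_x(t)$ outside an event of probability at most $2N^2\e^{-N/2}\leq D/T$. Hence $a_x(t):=\E_G[f_x(t)]$ satisfies
\begin{equation}
\E_G[f_x(t)^2]\leq a_x(t)^2+D/T\ . \label{step2}
\end{equation}

\medskip\noindent\emph{Step 3: Use of the entropy bound.} Divide $[0,T]$ into $m:=\lceil T^2\rceil$ equal intervals $I_j$. Let $\varrho_{b,j}\in\U_{B_b}$ be the density of the average of $\E_G[\psi'\circ\tau_t]$ over $t\in I_j$. The mean of these densities over $j$ is the density $\bar\varrho_b$ of Theorem \ref{thm entropy} for $\psi'$.

The function $a_x$ is Lipschitz with constant $2r^d$. So, if $x+\Lambda_r\subset B_b$ and $t\in I_j$,
\[
|a_x(t)-\tr(\varrho_{b,j}A_x)|\leq D/T\ .
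\]
These sites $x$ fall into at most $r^d$ classes, within each of which the sets $x+\Lambda_r$ are disjoint. By (S2) and (S3),
\[
\sum_{x:\,x+\Lambda_r\subset B_b}\tr(\varrho_{b,j}A_x)^2\leq2r^dS(\varrho_{b,j})\ .
\]
Average over $j$, sum over $b$, and apply (S1) and Theorem \ref{thm entropy}:
\[
\sum_{x\in y+\mathcal C}\frac1T\int_0^T\E_\psi[a_x(t)^2]\,\dd t\leq2r^dM\big(2\ln(\lambda T)+D+\ln m\big)+\frac{D|\mathcal C|}T\ .
\]

\medskip\noindent\emph{Step 4: Conclusion.} Combine this with (\ref{central})--(\ref{step2}) and integrate over the frozen variables. Since $\lambda\leq1$ and $T\geq\ell^d$,
\[
\frac1{|\mathcal C|}\sum_{x\in y+\mathcal C}\frac1T\int_0^T\E\big[|\psi(\tau_t(A_x))|^2\big]\dd t\leq D\,\ell^{-d}\ln T\ .
\]
This holds for every $y$. Averaging over $y\in\Lambda_R$ and letting $R\to\infty$ gives the bound of Theorem \ref{thm therm}.\qed

\subsection{Appendix: a Polynomial Light Cone}

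The following estimate is of a known type. We include its proof, which splits the interaction by range as in \cite{MKN}.

\begin{lemma}[Polynomial light cone]\label{lem cone}\mbox{}\newline
Let $\tau$ be the dynamics of an interaction $\Psi$ with $\|\Psi\|_{\mathcal W}\leq1$. Let $X$ be a translate of $\Lambda_r$, let $A\in\U_X$ with $\|A\|\leq1$, and let $T\geq7$. If a finite set $\Gamma$ contains all sites within distance $T^{d+4}$ of $X$, then
\[
\|\tau_t(A)-\Pi_\Gamma(\tau_t(A))\|\leq D/T\ ,\qquad t\in[0,T]\ .
\]
\end{lemma}

\begin{proof}
Let $\tau^R$ be the dynamics of the terms of diameter at most $R:=T^{d+2}$. Note that $\sum_{Y\ni x}|Y|\sup_t\|\Psi_Y(t)\|\leq1$ for all $x$. For $B\in\U_Y$ and $0\leq s\leq t\leq T$, the Lieb--Robinson iteration \cite{NSY} gives
\begin{align}
\|[\tau^R_{t,s}(A),B]\|&\leq2|X|\,\|B\|\sum_{j\geq\mathrm{dist}(X,Y)/R}\frac{(2T)^j}{j!}\notag\\
&\leq2|X|\,\|B\|\,\e^{6T-\mathrm{dist}(X,Y)/R}\ . \label{LR}
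\end{align}
The map $\Pi_\Gamma$ is a limit of averages over conjugations by unitaries outside $\Gamma$. Since $T^{d+4}\geq7RT$, (\ref{LR}) implies
\[
\|\tau^R_t(A)-\Pi_\Gamma(\tau^R_t(A))\|\leq2|X|\e^{-T}\ .
\]
The terms of diameter larger than $R$ that contain a given site have total norm at most $R^{-d-1}$. Assign each such term to one of its sites nearest to $X$. Duhamel's formula and (\ref{LR}) then yield
\begin{align*}
\|\tau_t(A)-\tau_t^R(A)\|&\leq2TR^{-d-1}\sum_{x\in\Z^d}\min\big\{1,|X|\e^{6T-\mathrm{dist}(x,X)/R}\big\}\\
&\leq DTR^{-d-1}(RT)^d=D/T\ .
\end{align*}
The last two estimates prove the lemma.
\end{proof}

\end{document}
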